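\documentclass[11pt]{amsart}

\usepackage{amsmath, amsthm, amsfonts}
\newtheorem{prop}{Proposition}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\un}{\mathbf{1}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\En}{\mathcal{E}}
\DeclareMathOperator{\cof}{cof}


\title[The range of a martingale in dimension $d\geq 2$]{The range of a uniformly elliptic martingale in dimension $d\geq 2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that every uniformly elliptic martingale with bounded steps on $\Z^d$ visits, up to a constant factor, at least as many sites as the simple random walk: $n/\log n$ in $n$ steps if $d=2$, and $n$ if $d\geq 3$. Sharp results follow for generalized excited random walks with weak or decaying excitation.
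\end{abstract}

\maketitle

\section{Introduction}

A uniformly elliptic martingale with parameters $K,\kappa>0$ is a process $(X_n)_{n\geq0}$ on $\Z^d$, adapted to a filtration $(\F_n)_{n\geq 0}$, whose steps $\xi_n:=X_{n+1}-X_n$ satisfy $|\xi_n|\leq K$ and
\begin{equation}\label{e:regular}
\E(\xi_n|\F_n)=0,\qquad \E\big((\xi_n\cdot e)^2|\F_n\big)\geq\kappa\ \mbox{ for every unit vector } e.
\end{equation}
The law of a step may depend on the whole past. It may, for instance, be chosen by a controller who tries to keep the walk on sites already visited. We ask how small the range $R_n:=\#\{X_0,\ldots,X_n\}$ can be.

For the simple random walk, Dvoretzky and Erd\H{o}s~\cite{DvoErd} found that $R_n$ is of order $n/\log n$ when $d=2$ and of order $n$ when $d\geq3$. The question for more general walks arose from the excited random walk of Benjamini and Wilson~\cite{BenWil}, which is pushed in a fixed direction at each first visit to a site. B\'erard and Ram\'{\i}rez~\cite{BerRam} obtained the law of large numbers and the central limit theorem for that model from a lower bound on its range with exponent larger than $1/2$. Menshikov, Popov, Ram\'{\i}rez and Vachkovskaia~\cite{MPRV} extended the method to walks that are only martingales between first visits. To do so they proved that $R_n\geq n^{1/2+\alpha}$ with high probability, for a small $\alpha>0$ depending on the parameters. Menshikov and Popov~\cite{MenPop} obtained such a bound for a class of submartingales.

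To our knowledge this has remained the best general bound, and the true order has been open. The proofs in~\cite{MPRV,MenPop} control the largest number of visits to a site. This cannot give the right order, since a martingale can be steered back to its starting point polynomially often. In particular it can be recurrent in any dimension, see~\cite{PPS}. Finer results concern particular balanced excited walks in the plane~\cite{AHR,Qin}, which do not satisfy (\ref{e:regular}) at all times.

Our main result is that no controller can gain more than a constant factor over the simple random walk.

\begin{theorem}\label{t:range}
Let $d\geq2$. There exists $c=c(d,K,\kappa)>0$ such that the following holds for every uniformly elliptic martingale and all $n\geq3$.
\begin{itemize}
\item[(i)] (Dimension $d\geq3$). For $1\leq m\leq cn$,
$$\P(R_n\leq m)\leq\exp\big(-cn\,m^{-2/d}\big).$$
Moreover, $\liminf_{n\to\infty}R_n/n\geq c$ a.s.
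\item[(ii)] (Dimension $d=2$). For $1\leq m\leq cn/\log n$,
$$\P(R_n\leq m)\leq\exp\big(-cn\,m^{-1}(\log n)^{-1/2}\big).$$
Moreover, $\liminf_{n\to\infty}R_n\log n/n\geq c$ a.s.
\end{itemize}
\end{theorem}

Both almost sure bounds are optimal by~\cite{DvoErd}. The tail bound in (i) is optimal too, as one sees by confining a simple random walk to a ball of volume $m$. We do not know whether the factor $(\log n)^{-1/2}$ in (ii) can be removed.

Our second result concerns generalized excited random walks with Bernoulli excitations. Fix a unit vector $\ell$, a number $\lambda>0$ and a sequence $(p_n)_{n\geq 0}$ in $(0,1]$. Let $X$ be an adapted process on $\Z^d$, with $X_0=0$ and $|\xi_n|\leq K$. Let $U_n$ be uniform on $[0,1]$, independent of $\F_n$ and $\F_{n+1}$-measurable, and put $\G_n:=\sigma(\F_n,U_n)$. The time $n$ is \emph{fresh} if $X_n\notin\{X_0,\ldots,X_{n-1}\}$. It is \emph{excited} if it is fresh and $U_n\leq p_n$. We assume that $\E(\xi_n\cdot\ell|\G_n)\geq\lambda$ at excited times, and that (\ref{e:regular}) holds with respect to $\G_n$ at all other times.

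For constant $p_n$, the speed is positive by~\cite{MPRV}, where its order of magnitude is not determined. Excitations decaying like $n^{-\beta}$ were studied in~\cite{AIV,AIVZ}. Transience in direction $\ell$ is obtained there only for small $\beta$, below $1/6$, and diffusive limits are obtained, under further assumptions, for $\beta>1/2$.

\begin{theorem}\label{t:excited} Let $d\geq2$.
\begin{itemize}
\item[(i)] (Decaying excitation). Let $p_n=\min(1,a(n+1)^{-\beta})$ with $a,\beta>0$. If $\beta<1/2$, then $X_n\cdot\ell\to+\infty$ a.s. If $\beta\geq1/2$, then a.s. $X_n\cdot\ell$ is unbounded both above and below.
\item[(ii)] (Weak excitation). There exists $c=c(d,K,\kappa,\lambda)>0$ such that, if $p_n=p$ for all $n$, then a.s.
$$\liminf_{n\to\infty}n^{-1}X_n\cdot\ell\geq
\begin{cases}cp/\log(e/p)&\mbox{if } d=2,\\ cp&\mbox{if } d\geq3.\end{cases}$$
\end{itemize}
\end{theorem}

Both orders in (ii) are optimal, see Remark~\ref{r:sharp}.

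The argument of~\cite{BerRam} has two parts. First, the displacement is the sum of one push per fresh site and of a martingale, so a bound on the range gives a bound on the displacement. Second, a displacement bound that is sublinear but larger than the fluctuations yields many attempts at a renewal, and hence linear speed. Our proof of Theorem~\ref{t:range} resembles the first part run backwards. We construct a non-negative process which receives a bounded push (logarithmic if $d=2$) at most once per site, and otherwise has a negative drift. To stay non-negative it needs many pushes, so the walk must visit many sites. Theorem~\ref{t:excited} is then proved by running the argument of~\cite{BerRam} forwards.

The non-negative process is the value, at the position of the walk, of a Monge--Amp\`ere potential with charges at visited sites. The use of such potentials to bound the time spent in a \emph{fixed} set goes back to Aleksandrov and Krylov~\cite{Kry}, and on the lattice to Lawler~\cite{Law}. Here the set grows with the walk, and the main point is to bound the cost of one more charge. That bound is a form of the Green function estimate for the linearized Monge--Amp\`ere operator, see~\cite{TiaWan,Le}. We prove it directly, using a Poincar\'e inequality on sections (compare~\cite{Mal}) and Maz'ya's truncation method~\cite{Maz}.

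Section~\ref{s:not} fixes the notation. In Section~\ref{s:renewal} we state the key estimate and deduce both theorems from it. The key estimate is proved in Section~\ref{s:estimate}.

\section{Notations}\label{s:not}

We write $B(x,r)$ for the closed Euclidean ball, and $|S|$ for the volume of $S\subset\R^d$. For $s\geq e$, let
$$g_s:=\log s\ \mbox{ if } d=2,\qquad g_s:=1\ \mbox{ if } d\geq3.$$
The letters $c,C$ denote positive constants that may change from line to line. They depend only on $d,K,\kappa$ and, for excited walks, on $\lambda$.

Given an adapted process with steps bounded by $K$, call the time $n$ \emph{regular} if (\ref{e:regular}) holds at that time. This is an $\F_n$-measurable event. Let $N_n$ be the number of times in $[0,n)$ that are not regular.

For an excited walk we apply this definition with the filtration $(\G_n)$, so that $N_n$ counts the excited times. We write
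$$h_n:=X_n\cdot\ell=D_n+M_n,\qquad D_n:=\sum_{t<n}\E(\xi_t\cdot\ell|\G_t).$$
Here $M$ is a martingale with increments bounded by $2K$. The process $D$ is constant except at excited times, where it increases by an amount in $[\lambda,K]$.

The variables $U_t$ read at the successive fresh times are i.i.d. Consider a time interval beginning at an $(\F_n)$-stopping time, on which $p_t\geq p$. By Chernoff's bound, conditionally on the past and for every $j>0$,
\begin{equation}\label{e:chernoff}
\P\big(\mbox{at least $j$ of its times are fresh, at most $pj/2$ are excited}\big)\leq e^{-pj/8}.
\end{equation}

\section{Range, displacement and renewals}\label{s:renewal}

All our results rest on the following estimate, whose proof occupies Section~\ref{s:estimate}.

\begin{prop}\label{p:key}
There exists $c_0=c_0(d,K,\kappa)>0$ with the following property. Let $X$ be any adapted process on $\Z^d$ with steps bounded by $K$. Let $n\geq3$, $m\geq1$, $k\geq0$ and $\Gamma:=m^{1/d}g_n^{1/4}$. If $mg_n\leq c_0n$ and $k\Gamma\leq c_0n$, then
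$$\P(R_n\leq m,\ N_n\leq k\,|\,\F_0)\leq\exp(-c_0n/\Gamma^2).$$
\end{prop}

\begin{proof}[Proof of Theorem~\ref{t:range}]
The tail bounds are the case $k=0$. For $m=c_0n/g_n$ they are $\exp(-cn^{1-2/d})$ if $d\geq3$, and $\exp(-\sqrt{\log n})$ if $d=2$. Both are summable along $n=2^j$. The Borel--Cantelli lemma and the monotonicity of $R_n$ give the almost sure bounds.
\end{proof}

\begin{remark}
Suppose that the number of non-regular departures from each site is bounded, with no condition on their drifts. Then $N_n=O(R_n)$, and Proposition~\ref{p:key} gives $\liminf_n n^{-d/(d+1)}g_n^{1/6}R_n>0$ a.s. For the once-reinforced random walk, the lower bound $d/(d+1)$ on the range exponent is due to Bou-Rabee and Peres~\cite{BouPer}.
\end{remark}

\begin{proof}[Proof of Theorem~\ref{t:excited} (i)]
Let $\beta<1/2$ and choose $\delta>0$ with $\beta+4\delta<1/2$. Take $m=n^{1-3\delta}$ and $k=n^{1/2+\delta}$. Then $k\Gamma\leq n^{1-\delta/2}g_n^{1/4}$, so Proposition~\ref{p:key} shows that $\P(R_n\leq m,N_n\leq k)$ is summable in $n$. If $R_n>m$, at least $\lfloor m\rfloor$ times in $[0,n)$ are fresh. Since $p_n\lfloor m\rfloor/2\geq k$ for large $n$, (\ref{e:chernoff}) shows that $\P(R_n>m,N_n\leq k)$ is summable as well. Hence a.s. $D_n\geq\lambda n^{1/2+\delta}$ for large $n$, while $M_n=o(n^{1/2+\delta})$ by Azuma's inequality.

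If $\beta\geq1/2$, then a.s. $N_n\leq\sum_{t<n}\un(U_t\leq p_t)=O(\sqrt n)$, so $D_n=O(\sqrt n)$. The predictable quadratic variation of $M$ at time $n$ is at least $\kappa(n-N_n)$. By the law of the iterated logarithm for martingales with bounded increments~\cite{Sto}, $M_n/\sqrt n$ is unbounded above and below.
\end{proof}

In the rest of this section $p_n=p$. We use two constants $\epsilon\leq1$ and $A\geq\max(K,3)$ with $\epsilon A^2\geq3$, to be chosen independently of $p$. Put
$$L:=Ag_{e/p}/p,\qquad T_j:=\inf\{n;\ h_n\geq jL\},\qquad t_i:=\lceil\epsilon\, i^{7/4}L^2\rceil.$$
The times $T_j$ are a.s. finite. Indeed, a martingale with bounded increments either converges or is unbounded above, which settles the case $D_\infty=+\infty$. If $D_\infty<+\infty$, all late times are regular and $M$ does not converge.

Call the level $j\geq1$ \emph{clear} if at most $4L/(\lambda p)$ times in $[T_{j-1},T_j)$ are fresh. By optional stopping,
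$$\E(D_{T_j}-D_{T_{j-1}}|\F_{T_{j-1}})\leq L+K\leq2L.$$
The left side is at least $\lambda p$ times the conditional mean number of fresh times in $[T_{j-1},T_j)$. Markov's inequality therefore gives
\begin{equation}\label{e:clear}
\P(j\mbox{ is clear}\,|\,\F_{T_{j-1}})\geq1/2.
\end{equation}
Next, let $I_j\in\{1,2,\ldots,+\infty\}$ be the first $i\geq1$ for which the event
$$\{T_{j+i}\leq T_j+t_i\}\cap\{h_t\geq(j-1)L\mbox{ for all }T_j\leq t\leq T_{j+i}\}$$
fails. Note that $\{I_j=i\}\in\F_{T_{j+i}}$.

\begin{lemma}\label{l:trial}
One can choose $\epsilon$ and $A$ so that, on the event that $j$ is clear, $\P(I_j=i|\F_{T_j})\leq q_i$ for all $i\geq1$, where $\sum_iq_i\leq1/2$ and $q_i\leq C\exp(-ci^{1/4})$.
\end{lemma}

\begin{proof}
All probabilities are conditional on $\F_{T_j}$. Let $W:=[T_j,T_j+t_i]$. By Azuma's maximal inequality,
\begin{equation}\label{e:mart}
\max_{t\in W}|M_t-M_{T_j}|<iL/2
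\end{equation}
holds except with probability $2\exp(-i^{1/4}/(64K^2\epsilon))$.

Assume that (\ref{e:mart}) holds and that $I_j=i$. Up to time $T_{j+i-1}$ the process $h$ has not gone below $(j-1)L$. It cannot do so in the rest of $W$, because $D$ is non-decreasing and $M$ varies by less than $iL$. Hence $T_{j+i}>T_j+t_i$. It follows that $D$ increases by at most $3iL/2$ over $W$, so at most $k_i:=2iL/\lambda$ times in $[T_j,T_j+t_i)$ are excited.

Let $m_i:=9iL/(\lambda p)$, and suppose first that more than $m_i$ sites are visited during $W$. All these sites $x$ satisfy $x\cdot\ell\geq(j-1)L$, so none was visited before $T_{j-1}$. Since $j$ is clear, at most $4L/(\lambda p)$ of them were visited before $T_j$. Thus at least $2k_i/p$ times in $[T_j,T_j+t_i)$ are fresh. By (\ref{e:chernoff}), this case has probability at most $e^{-k_i/4}\leq e^{-iA/(2\lambda)}$.

Suppose now that at most $m_i$ sites are visited. We apply Proposition~\ref{p:key} from time $T_j$ on, with $(n,m,k)=(t_i,m_i,k_i)$. Since $g_{t_i}\leq Cg_{e/p}\,i^{1/4}\log A$, we have
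$$\Gamma^2\leq m_ig_{t_i}\leq\eta\, i^{5/4}L^2,\qquad k_i\Gamma\leq C\sqrt\eta\,i^{13/8}L^2,\qquad\mbox{where }\eta:=CA^{-1}\log A.$$
For given $\epsilon$ and large $A$, the hypotheses of the proposition therefore hold for all $i$. This case has probability at most $\exp(-c_0\epsilon\, i^{1/2}/\eta)$.

Let $q_i$ be the sum of the three bounds. It suffices to take $\epsilon$ small, and then $A$ large.
\end{proof}

We fix such $\epsilon$ and $A$, and let $\tau_j:=T_{j+1}-T_j$.

\begin{lemma}\label{l:passage}
For $1\leq i\leq j$, we have $\P(\tau_j>t_i|\F_{T_{j-i}})\leq\rho_i:=C\exp(-ci^{1/8})$.
\end{lemma}

\begin{proof}
We make successive attempts, the first one beginning at level $j-i$. An attempt beginning at level $s$ has length $1$ if $s+1$ is not clear, and length $1+I_{s+1}$ otherwise. If its length $l$ is finite, this is known at time $T_{s+l}$, and the next attempt begins at level $s+l$. If its length is infinite, we stop and put $j^*:=s+1$.

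By (\ref{e:clear}) and Lemma~\ref{l:trial}, given the past, each attempt is infinite with probability at least $1/4$, and has length $l\geq2$ with probability at most $q_{l-1}$. If $j^*>j$, then either more than $\sqrt i-1$ attempts are finite, or one of the first $\lceil\sqrt i\,\rceil$ attempts has a finite length larger than $\sqrt i$. This has probability at most $\rho_i$. If $j^*\leq j$, then
$$\tau_j\leq T_{j+1}-T_{j^*}\leq t_{j+1-j^*}\leq t_i. \qedhere$$
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:excited} (ii)]
Put $i_n:=\lceil n^{1/10}\rceil$. By Lemma~\ref{l:passage}, a.s. $\tau_j\leq t_{i_j}$ for all large $j$. Hence
$$T_n\leq O(1)+nt_1+\sum_{i=1}^{i_n}t_{i+1}\,\#\{i\leq j<n;\ \tau_j>t_i\}.$$
For fixed $i\leq i_n$, split the indices $j$ into residue classes modulo $i+1$. Since $\tau_{j-i-1}$ is $\F_{T_{j-i}}$-measurable, Lemma~\ref{l:passage} and Azuma's inequality apply in each class. They show that the cardinality above is at most $n\rho_i+n^{2/3}$, except with probability $(i+1)\exp(-cn^{1/3}/i)$. These probabilities are summable over $n$ and $i\leq i_n$. As $n^{2/3}i_n^{11/4}=o(n)$, we obtain a.s.
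$$\limsup_{n\to\infty}T_n/n\leq t_1+\sum_{i\geq1}t_{i+1}\rho_i\leq CL^2.$$
For $T_j\leq n<T_{j+1}$ we have $h_n\geq jL-2\max_{t\leq n}|M_t|$, and the last term is a.s. $o(n)$. So $\liminf_n h_n/n\geq1/(CL)$, which is the claim.
\end{proof}

\begin{remark}\label{r:sharp}
Almost surely, $h_n\leq KN_n+o(n)$ and $N_n=pR_n+o(n)$. Thus $\limsup h_n/n\leq Kp$ in every dimension. Now let $d=2$, and let the non-excited steps be those of the simple random walk. On a block of $s=\lceil p^{-1/2}\rceil$ steps, the walk agrees with a simple random walk except with probability $sp$. By~\cite{DvoErd}, the conditional mean number of fresh times in the block is at most $Cs/\log(e/p)$. Hence $\limsup h_n/n\leq Cp/\log(e/p)$. The walk of~\cite{BenWil} with bias parameter $(1+p)/2$ is of this type, so its speed in the plane is of exact order $p/\log(e/p)$.
\end{remark}

\section{Estimate on the lower tail of $R_n$}\label{s:estimate}

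We may assume that $X_0=0$. By taking $c_0$ small, we may also assume that $n$ is large and that $m\leq n$. Let $b:=n^2$ and let $\Omega$ be the open ball of radius $b$ centered at the origin. Up to time $n$, the walk stays in $B(0,b/4)$.

\subsection{A Monge--Amp\`ere potential and flat sites}

Put
$$r:=\min\big(1/4,\ \kappa/(10K)\big),\qquad\Lambda:=|B(0,1)|\,(2K^2/r)^d.$$
Fix a smooth function $\chi\geq0$ with integral $1$ and support in $B(0,r)$, and write $\chi_x:=\chi(\cdot-x)$. From now on $A$ denotes a subset of $\Z^d\cap B(0,b/4)$. By~\cite{CNS}, there is a unique convex function $u_A\in C^\infty(\overline\Omega)$ such that
$$\det D^2u_A=1+\Lambda\sum_{x\in A}\chi_x\ \mbox{ in }\Omega,\qquad u_A=b^2/2\ \mbox{ on }\partial\Omega.$$
The functions $\chi_x$ have disjoint supports, so $1\leq\det D^2u_A\leq C$. Clearly $u_\emptyset(y)=|y|^2/2$. We define
$$w_A:=u_\emptyset-u_A,\qquad Y_A(x):=\int w_A\,\chi_x .$$

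We use two standard facts from~\cite{Gut}. The first is the comparison principle: of two convex functions with the same boundary values, the one with the larger Hessian determinant is the smaller. It shows that $w_A$ increases with $A$, and that
\begin{equation}\label{e:barrier}
0\leq w_A(y)\leq C(b^2-|y|^2).
\end{equation}
The second concerns the \emph{sections}
$$S_h:=\{y\in\Omega;\ u_A(y)-u_A(y_0)-\nabla u_A(y_0)\cdot(y-y_0)<h\}$$
at a point $y_0$. If the closure of $S_h$ lies in $\Omega$, the two-sided bound on the determinant implies
\begin{equation}\label{e:volume}
c\,h^{d/2}\leq|S_h|\leq C\,h^{d/2}.
\end{equation}

\begin{definition}
Let $\delta_A(y):=\max_{|z|\leq4r}\big(u_A(y+z)-u_A(y)-\nabla u_A(y)\cdot z\big)$. A site $x\in\Z^d\cap B(0,b/4)$ is \emph{flat} for $A$ if $\delta_A(y)<4K^2$ for some $y\in B(x,r)$.
\end{definition}

\begin{lemma}\label{l:drift}
No site of $A$ is flat for $A$. If $x$ is not flat for $A$, and $\xi$ is a centered random vector with $|\xi|\leq K$ and $\E((\xi\cdot e)^2)\geq\kappa$ for all unit vectors $e$, then
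$$\E\,Y_A(x+\xi)-Y_A(x)\leq-K^2/2.$$
\end{lemma}

\begin{proof}
Fix $y\in B(x,r)$, and write $\delta:=\delta_A(y)$ and
$$\varphi(z):=u_A(y+z)-u_A(y)-\nabla u_A(y)\cdot z.$$
The function $\varphi$ is convex, and $0\leq\varphi\leq\delta$ on $B(0,4r)$. Hence $|\nabla\varphi|\leq\delta/(2r)$ on $B(0,2r)$. If $x\in A$, this gives
$$\Lambda\leq\int_{B(x,r)}\det D^2u_A=|\nabla u_A(B(x,r))|\leq|B(0,1)|\,\big(\delta/(2r)\big)^d,$$
that is, $\delta\geq4K^2$. This proves the first statement.

The maximum defining $\delta$ is attained at a point $4re$ with $|e|=1$, where $\nabla\varphi=se$ for some $s\geq0$. By convexity, $s\geq\delta/(4r)$ and $\varphi(z)\geq s(z\cdot e-4r)_+$ for all $z$. Moreover,
$$\E(\xi\cdot e)_+=\tfrac12\E|\xi\cdot e|\geq\kappa/(2K)\geq5r.$$
Consequently $\E\,u_A(y+\xi)-u_A(y)=\E\,\varphi(\xi)\geq sr\geq\delta/4$, which is at least $K^2$ when $x$ is not flat. On the other hand $\E\,u_\emptyset(y+\xi)-u_\emptyset(y)\leq K^2/2$. Subtract, and integrate against $\chi_x(y)\,dy$.
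\end{proof}

\subsection{Estimates on the potential}

For a Lipschitz function $f$ on $\Omega$, let
$$\En_A(f):=\int_\Omega\big\langle(D^2u_A)^{-1}\nabla f,\nabla f\big\rangle .$$

\begin{lemma}\label{l:energy}
Let $A\subset A'$ and $\psi:=w_{A'}-w_A$. Let $f:=\min((\psi-a)_+,a')$, where $a\geq0$ and $0\leq a'\leq+\infty$. Then
$$\En_A(f)\leq d\Lambda\sum_{x\in A'\setminus A}\int f\chi_x .$$
\end{lemma}

\begin{proof}
Let $u_s:=(1-s)u_A+su_{A'}$. The cofactor matrix of a Hessian is divergence free, so
$$\Lambda\sum_{x\in A'\setminus A}\chi_x=\det D^2u_{A'}-\det D^2u_A=-\int_0^1\operatorname{div}\big(\cof(D^2u_s)\nabla\psi\big)\,ds.$$
The function $f$ vanishes on $\partial\Omega$, and at almost every point $\nabla f$ equals either $\nabla\psi$ or $0$. Multiplying by $f$ and integrating by parts, we get
$$\Lambda\sum_{x\in A'\setminus A}\int f\chi_x=\int_0^1\int_\Omega\big\langle\cof(D^2u_s)\nabla f,\nabla f\big\rangle\,ds .$$
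For a unit vector $e$, the number $\langle\cof(P)e,e\rangle$ is the determinant of the quadratic form $P$ restricted to $e^\perp$. So $\cof$ is monotone on positive definite matrices, and
$$\cof(D^2u_s)\geq(1-s)^{d-1}\cof(D^2u_A)\geq(1-s)^{d-1}(D^2u_A)^{-1},$$
where the last step uses $\det D^2u_A\geq1$. It remains to integrate in $s$.
\end{proof}

\begin{lemma}\label{l:gradient}
If $\#A\leq m$, then $|\nabla w_A|\leq C\Gamma$ on $B(0,b/2)$.
\end{lemma}

\begin{proof}
We may assume that $A\neq\emptyset$. Write $w:=w_A$, $H:=\max w=w(y^*)$ and $E:=\int|\nabla w|^2$. Lemma~\ref{l:energy}, applied to $\emptyset\subset A$, gives $E\leq CmH$.

By (\ref{e:barrier}), there is a constant $c_1\in(0,1/2]$ such that $\rho:=c_1\sqrt H\leq b$. Choose a closed ball of radius $\rho$ which contains $y^*$ and lies in $\overline\Omega$. For $z$ in this ball, the convexity of $u_A$ gives
$$w\Big(\frac{y^*+z}2\Big)\geq\frac{w(y^*)+w(z)}2-\frac{|y^*-z|^2}8\geq\frac H4 .$$
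Thus $w\geq H/4$ on a ball of radius $\rho/2$, while $w=0$ on $\partial\Omega$. The Newtonian capacity of a ball then yields $E\geq cH^2\rho^{d-2}$ if $d\geq3$, and $E\geq cH^2/\log(4b/\rho)$ if $d=2$. Comparing with $E\leq CmH$, we find that either $H\leq1$ or $H\leq Cm^{2/d}g_n$. In both cases
\begin{equation}\label{e:total}
E\leq Cm^{1+2/d}g_n .
\end{equation}

Now let $y\in B(0,b/2)$ and $t:=|\nabla w(y)|>0$. Let $e$ be a unit vector with $\nabla w(y)\cdot e\geq t/2$, and let $0<s<s_0:=\min(t/4,b/2)$. By convexity, $\nabla u_A(y-se)\cdot e\leq\nabla u_A(y)\cdot e$. In terms of $w$, this reads
$$\nabla w(y-se)\cdot e\geq\nabla w(y)\cdot e-s\geq t/4 .$$
The points $y-se$ fill a region of volume $cs_0^d$, so $E\geq ct^2s_0^d$. By (\ref{e:total}), $E$ is much smaller than $b^{d+2}$, which forces $s_0=t/4$. Hence $t^{d+2}\leq Cm^{1+2/d}g_n$, and the claim follows.
\end{proof}

\begin{lemma}\label{l:poincare}
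Let $S=S_h$ be a section of $u_A$ whose closure lies in $\Omega$. For every Lipschitz function $f$,
$$\frac1{|S|^2}\int_S\int_S|f(y)-f(z)|\,dy\,dz\leq C\big(h^{1-d/2}\,\En_A(f)\big)^{1/2}.$$
\end{lemma}

\begin{proof}
By approximation we may assume that $f$ is smooth. Let $P$ be $u_A$ minus the affine function defining $S$, so that $0\leq P\leq h$ in $S$ and $P=h$ on $\partial S$. Let $\Phi:=\langle(D^2u_A)^{-1}\nabla f,\nabla f\rangle$ and $y_t:=(1-t)y+tz$. The Cauchy--Schwarz inequality along the segment from $y$ to $z$ gives
$$|f(y)-f(z)|\leq\Big(\int_0^1\Phi(y_t)\,dt\Big)^{1/2}\big\langle\nabla P(y)-\nabla P(z),y-z\big\rangle^{1/2}.$$
Let $y$ and $z$ be independent and uniform in the convex set $S$. For each $t$, the density of $y_t$ is at most $2^d/|S|$, so $\int_0^1\Phi(y_t)\,dt$ has mean at most $2^d\En_A(f)/|S|$. For fixed $z$, an integration by parts gives
$$\int_S\nabla P(y)\cdot(y-z)\,dy=d\int_S(h-P)\leq dh|S| .$$
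By symmetry, $\langle\nabla P(y)-\nabla P(z),y-z\rangle$ thus has mean at most $2dh$. We conclude with the Cauchy--Schwarz inequality and (\ref{e:volume}).
\end{proof}

The next lemma bounds the push caused by one new charge. It is essential that the bound does not depend on the geometry of $A$.

\begin{lemma}\label{l:charge}
If $\#A\leq m$ and $x$ is flat for $A$, then $Y_{A\cup\{x\}}(x)-Y_A(x)\leq Cg_n$.
\end{lemma}

\begin{proof}
Let $\psi:=w_{A\cup\{x\}}-w_A\geq0$. We have to bound $\int\psi\chi_x$. Choose $y_0\in B(x,r)$ with $\delta_A(y_0)<h_0:=4K^2$, and consider the sections $S_h$ of $u_A$ at $y_0$. By the choice of $y_0$, the section $S_{h_0}$ contains $B(x,r)$.

For $y\in\partial\Omega$ we have $w_A(y)=0$ and $|y-y_0|\geq b/2$. Also $|\nabla w_A(y_0)|\leq b/8$ by Lemma~\ref{l:gradient}. Therefore
\begin{multline*}
u_A(y)-u_A(y_0)-\nabla u_A(y_0)\cdot(y-y_0)\\
=\tfrac12|y-y_0|^2+w_A(y_0)+\nabla w_A(y_0)\cdot(y-y_0)\geq b^2/16 .
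\end{multline*}
Put $h_j:=2^jh_0$, and let $J$ be the largest index with $h_J<b^2/16$. Then $J\leq C\log n$, and (\ref{e:volume}) and Lemma~\ref{l:poincare} apply to $S_{h_0},\ldots,S_{h_J}$. Let $\mu_j$ be a median of $\psi$ on $S_{h_j}$. We now apply Lemma~\ref{l:energy} to three truncations of $\psi$.

\emph{The smallest section.} Let $f:=(\psi-\mu_0)_+$ and $I:=\int f\chi_x$. We have $|S_{h_0}|\leq C$, and $f$ vanishes on at least half of $S_{h_0}$. Lemmas~\ref{l:poincare} and~\ref{l:energy} give
$$I\leq C\int_{S_{h_0}}f\leq C\En_A(f)^{1/2}\leq CI^{1/2}.$$
Hence $I\leq C$, and $\int\psi\chi_x\leq\mu_0+C$.

\emph{Two consecutive sections.} For $j<J$, let $a:=\min(\mu_j,\mu_{j+1})$, $a':=|\mu_{j+1}-\mu_j|$ and $f:=\min((\psi-a)_+,a')$. Lemma~\ref{l:energy} gives $\En_A(f)\leq d\Lambda a'$. The function $f$ equals $0$ on at least half of one of the sections $S_{h_j},S_{h_{j+1}}$, and equals $a'$ on at least half of the other. By (\ref{e:volume}), each of these two subsets of $S_{h_{j+1}}$ has volume at least $c|S_{h_{j+1}}|$. Lemma~\ref{l:poincare} then gives $ca'\leq C(h_j^{1-d/2}a')^{1/2}$, that is,
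$$|\mu_{j+1}-\mu_j|\leq Ch_j^{1-d/2}.$$

\emph{The largest section.} Let $f:=\min(\psi,\mu_J)$, so that $\En_A(f)\leq d\Lambda\mu_J$. Since $|S_{h_J}|\geq cb^d$ and $f=0$ on $\partial\Omega$,
$$cb^d\mu_J\leq\int_\Omega f=-\frac1d\int_\Omega y\cdot\nabla f\leq\Big(\int_\Omega\langle D^2u_A\,y,y\rangle\Big)^{1/2}\En_A(f)^{1/2}.$$
By (\ref{e:barrier}), the normal derivative of $u_A$ on $\partial\Omega$ is at most $Cb$. Hence
$$\int_\Omega\langle D^2u_A\,y,y\rangle\leq b^2\int_\Omega\Delta u_A\leq Cb^{d+2},$$
and we obtain $\mu_J\leq Cb^{2-d}\leq C$.

Together, the three estimates give $\int\psi\chi_x\leq C+C\sum_{j<J}2^{j(1-d/2)}\leq Cg_n$.
\end{proof}

\subsection{Proof of Proposition~\ref{p:key}}

We define an adapted increasing sequence of sets of visited sites. Let $A_{-1}:=\emptyset$. For $0\leq t<n$, let $A_t:=A_{t-1}\cup\{X_t\}$ if $X_t$ is flat for $A_{t-1}$ and $\#A_{t-1}+1\leq m$. Otherwise let $A_t:=A_{t-1}$. Put
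$$Z_t:=Y_{A_t}(X_{t+1})-Y_{A_t}(X_t),\qquad Q:=\sum_{t<n}\big(Z_t-\E(Z_t|\F_t)\big).$$
Since $\#A_t\leq m$, Lemma~\ref{l:gradient} gives $|Z_t|\leq C\Gamma$. At most $m$ sites are ever added, so Lemma~\ref{l:charge} gives
\begin{equation}\label{e:balance}
0\leq Y_{A_{n-1}}(X_n)=\sum_{t<n}\big(Y_{A_t}(X_t)-Y_{A_{t-1}}(X_t)\big)+\sum_{t<n}Z_t\leq Cmg_n+\sum_{t<n}Z_t .
\end{equation}

Suppose now that $R_n\leq m$ and $N_n\leq k$. If $X_t$ is flat for $A_{t-1}$, then $X_t\notin A_{t-1}$ by Lemma~\ref{l:drift}. The set $A_{t-1}\cup\{X_t\}$ consists of visited sites, so it has at most $m$ elements, and $X_t$ is added. Thus $X_t$ is never flat for $A_t$. By Lemma~\ref{l:drift}, $\E(Z_t|\F_t)\leq-K^2/2$ at every regular time $t<n$. At the other times, of which there are at most $k$, we use $\E(Z_t|\F_t)\leq C\Gamma$. Inserting these bounds in (\ref{e:balance}), we find
$$Q\geq(n-k)K^2/2-Ck\Gamma-Cmg_n\geq nK^2/4,$$
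provided that $c_0$ is small enough; here we used $k\leq k\Gamma\leq c_0n$ and $mg_n\leq c_0n$.

Finally, $Q$ is a sum of $n$ martingale increments, each bounded by $C\Gamma$. Azuma's inequality gives
$$\P(R_n\leq m,\ N_n\leq k\,|\,\F_0)\leq\P(Q\geq nK^2/4\,|\,\F_0)\leq\exp(-cn/\Gamma^2).$$
Decreasing $c_0$ once more if necessary, we obtain the proposition. \qed

\end{document}
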